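\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\numberwithin{equation}{section}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\lf}{\mathfrak{l}}
\newcommand{\w}{\mathfrak{w}}
\newcommand{\vf}{\mathfrak{v}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\WF}{\operatorname{WF}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

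\title{The least growth of a Hilbert globalization of a Harish-Chandra module}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A Harish-Chandra module for a real reductive group has many Hilbert globalizations, and in each of them the operator norms grow at most exponentially. We find the least possible rate of growth, for every group and every module, and we construct a globalization that has it. The rate is given by the exponents and the wave front sets of the Jacquet modules. In particular we determine which modules can be realized on a Hilbert space with subexponential growth. This is the problem of Kunze and Stein on uniformly bounded representations, with ``bounded'' relaxed to ``subexponential''. The construction can be carried out continuously in analytic families.
\end{abstract}

\section*{Introduction}

By the Casselman-Wallach (C-W) theorem a Harish-Chandra module, $V$, for a real reductive group, $G$, has exactly one smooth globalization of moderate growth. Hilbert globalizations are far from unique, yet they are the usual road to the smooth one. In \cite{W2}, for example, Wallach globalizes a holomorphic family of Harish-Chandra modules by first completing it, locally in the parameter, to a family of Hilbert representations that satisfy
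\[
\|\pi(g)\|\leq C\e^{r|g|}.
\]
Here $|g|$ is the distance by which $g$ moves the base point of $G/K$. The method gives no information about the best $r$. That question is as old as the theory of analytic families, which began when Kunze and Stein \cite{KS} continued the principal series to uniformly bounded representations.

In this paper we determine the best $r$. Let $X\in\p$, let $\g_j$ be the $j$--eigenspace of $\ad X$ and let $\n_X=\sum_{j<0}\g_j$. The generalized $\mu$--eigenspace, $V_{X,\mu}$, of $X$ on $V/\n_XV$ is a Harish-Chandra module for the centralizer of $X$. Its wave front set is a cone of nilpotent elements of $\g_0$. Set
\[
r(V)=\sup\Big(\{0\}\cup\Big\{\re\mu+\tfrac12\sum_{j>0}j\operatorname{rank}(\ad e_{|\g_j})\ \Big|\ |X|=1,\ e\in\WF(V_{X,\mu})\Big\}\Big).
\]
The main result (Theorem \ref{main}) is that \emph{no Hilbert globalization of $V$ satisfies the estimate above with $r<r(V)$, and one of them satisfies it for every $r>r(V)$.}

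The terms with $e=0$ record the growth of the matrix coefficients. If $G$ has real rank one there are no others. In higher rank the others matter. For instance, the spherical principal series of $SL(3,\mathbb{R})$ at $\rho$ has bounded coefficients, but its least rate is $\sqrt{3/8}$ relative to the trace form. The theorem implies that the least rate depends only on the composition factors of $V$. For the minimal principal series of any semisimple group it shows that subexponential growth is possible exactly on the tube over an explicit polytope. Also, Wallach's local Hilbert globalization of an analytic family can be chosen to have the least rate at every parameter.

Kunze and Stein treated $SL(2,\mathbb{R})$ and found tubes of uniformly bounded principal series for the complex classical groups. In real rank one Cowling \cite{Co2} obtained the whole open strip, and Julg and Nishikawa \cite{JN} obtained slow exponential growth at its edge for $Sp(n,1)$. Strong property (T) (\cite{La}, \cite{LS}) shows that the rank one picture fails in higher rank. We know of no published result that gives the least rate for general modules in higher rank. For Banach globalizations of prescribed growth see \cite{BGKKS}. We do not decide which modules with $r(V)=0$ have a globalization that is actually bounded. Some do not, for example the spherical principal series of $SL(2,\mathbb{R})$ at $\rho$.

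Several of our tools are borrowed. The operator calculus is that of Nelson and Venkatesh \cite{NV}, carried over to non-unitary representations by transference \cite{CW}. The lower bound rests on an orthogonality argument of the kind that Cowling \cite{Co1} and Howe \cite{Ho2} used to estimate unitary coefficients. The flow in Section \ref{flow} is the Kirwan-Ness flow, which was studied on real nilpotent orbits by Schmid and Vilonen \cite{SV}. Splitting off an oscillator representation at a nilpotent element is familiar from generalized Whittaker models \cite{MW}. The general facts that we need about the calculus, wave front sets and matrix coefficients have been put in three appendices.

The proof runs as follows. After proving the lower bound we construct the norm. A vector that oscillates with a large nilpotent frequency, $\xi$, is measured at a point of $G/K$ from which $\xi$ looks small. That point is reached by a gradient flow. The flow does not increase distances, and this is why $G$ acts boundedly on the completion. We then estimate the growth one nilpotent orbit at a time, beginning with the largest. At a given orbit the part of a vector that drifts toward larger orbits is controlled by induction. From the rest we remove an oscillator representation and lower the frequency until the exponents of the Jacquet module take over. The ranks in the formula come from the decay of the coefficients of the oscillator representation.

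\section{Hilbert globalizations and Jacquet modules}\label{notation}

Let $G$ be a real reductive group of inner type (\cite{W1}), for example a connected semisimple group with finite center. Let $K$ be a maximal compact subgroup, $\theta$ the Cartan involution and $\g=\mathfrak{k}\oplus\p$ the real Lie algebra. Fix an invariant form, $B$, such that $|Y|^2=-B(Y,\theta Y)$ is positive definite, and use $B$ to identify $\g$ with $\g^*$. Let $o$ be the base point of $S=G/K$ and set $|g|=d(o,go)$. We write $g\xi$ for $\Ad(g)\xi$, and $gb$ for $b\circ\Ad(g)^{-1}$ if $b$ is a function on $\g$. Fix $C_0$ with $\|\Ad g\|\leq\e^{C_0|g|}$. The cone of nilpotent elements of $[\g,\g]$ is denoted $\mathcal{N}$. The letters $C,c$ stand for positive constants that may change from line to line.

A Hilbert globalization of $V$ is a strongly continuous representation, $(\pi,H)$, on a Hilbert space whose module of $K$--finite vectors is $V$. The C-W theorem (\cite{W1}, 11.6.7) says that the Fr\'echet space, $\overline V$, of its smooth vectors depends only on $V$, and that morphisms of Harish-Chandra modules extend continuously to these spaces. Set
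\[
r(H)=\inf\{r\geq0\mid\sup_g\e^{-r|g|}\|\pi(g)\|<\infty\}.
\]
We call the norm \emph{regular} if it is $K$--invariant and $\|\pi(g)\|\leq1+C|g|^{1/2}$ for $|g|\leq1$. If $A$ is large then $\int_G\|\pi(g)v\|^2\e^{-2A|g|}dg$ is the square of an equivalent norm with $\|\pi(g)\|\leq\e^{A|g|}$. This norm is regular.

Let $\kappa\in C_c^\infty(\g)$ be radial, with small support and equal to $1$ near $0$. For $T\geq1$ and $b(\xi)=\int\check b(Y)\e^{iB(\xi,Y)}dY$ set
\[
\Op_T(b)=\int_\g\check b(Y)\kappa(Y/T)\,\pi(\exp(Y/T))\,dY .
\]
We allow all $b$ for which the norms $|b|_j=\max_{|\alpha|\leq j}\sup_\xi(1+|\xi|)^{|\alpha|}|\partial^\alpha b(\xi)|$ are finite. Note that $\Op_T(1)=1$ and $\Op_{\lambda T}(b(\lambda\,\cdot))=\Op_T(b)$. The same formula with a subalgebra, $\vf$, in place of $\g$ defines $\Op^\vf_T(\beta)$ for functions $\beta$ on $\vf^*$. We fix a smooth radial function, $0\leq\chi\leq1$, that is supported in the unit ball and equal to $1$ on the ball of radius $\frac12$.

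Let $m$ be as in Lemma \ref{calc}, let $\delta=1/(1000(m+\dim G))$ and put
\[
\eps=\eps_T=T^{-\delta}.
\]
A family $b=b_T$ is \emph{slow} if $|b|_j\leq C_j\eps^{-2j}$ for all $j$. For operators, $P\approx Q$ means $\|P-Q\|=O(T^{-c})$. If the norm is regular and $b,b'$ are slow then Lemma \ref{calc} gives
\[
\Op_T(b)\Op_T(b')\approx\Op_T(bb'),\quad\Op_T(b)^*\approx\Op_T(\bar b),\quad\pi(g)\Op_T(b)\approx\Op_T(gb)\pi(g).
\]
Applying the lemma to $(\sup|b|^2+\eps-|b|^2)^{1/2}$ as well we find that $\|\Op_T(b)\|\leq\sup|b|+O(T^{-c})$. These facts will be used without comment. If the $b_i$ are $O(\eps^{-\dim G})$ real, uniformly slow functions with $\sum b_i^2=1$ on $\supp b$ then the lemma also gives
\begin{equation}\label{orth}
\|\Op_T(b)v\|^2=\sum_i\|\Op_T(b_ib)v\|^2+O(T^{-1/4})\|v\|^2 .
\end{equation}

\begin{definition}
A point $\xi\in\g$ lies outside $\WF(V)$ if $\|\Op_T(b)\|=O(T^{-\infty})$ for every $b\in C_c^\infty(\g)$ supported in some fixed neighborhood of $\xi$.
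\end{definition}

This is the usual wave front set (\cite{Ho1}, \cite{BV}); see Appendix \ref{appWF}.

Let $X\in\p$ and let $\g_j$, $\n=\n_X$ and $V_{X,\mu}$ be as in the introduction. Let $L$ be the centralizer of $X$, $\lf=\g_0$ and $a_t=\exp tX$. Each $V/\n^kV$ is a Harish-Chandra module for $L$ (\cite{W1}, 4.3). For $e\in\lf$ the ranks of $\ad e$ on $\g_j$ and $\g_{-j}$ agree, and we set
\[
\sigma(X,e)=\tfrac12\sum_{j>0}j\operatorname{rank}(\ad e_{|\g_j}).
\]

\begin{definition}
$r(V)$ is the supremum of $0$ and the numbers $\re\mu+\sigma(X,e)$ with $X\in\p$, $|X|=1$, $\mu\in\mathbb{C}$ and $e\in\WF(V_{X,\mu})$.
\end{definition}

\section{The lower bound}

In this section we use the language of Lemma \ref{carry}.

\begin{theorem}\label{lower}
Let $(\pi,H)$ be a Hilbert globalization of $V$. If $e\in\WF(V_{X,\mu})$ then
\[
\|\pi(a_t)\|\geq c\,\e^{t(\re\mu+\sigma(X,e))},\quad t\geq0 .
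\]
\end{theorem}

\begin{proof}
We may assume that the norm is regular. Let $W=V/(\n V+(X-\mu)V)$. The module $V_{X,\mu}$ has a finite filtration by quotients of $W$, so $e\in\WF(W)$ (Lemma \ref{wf}). By Frobenius reciprocity and the C-W theorem the projection extends to a continuous $L$--map $J:\overline V\rightarrow\overline W$ that is invariant under $\exp\n$. It is surjective because $\overline W$ is generated by $W$ under the Schwartz algebra of $L$ (\cite{W1}, 11.8). We measure vectors of $\overline W$ in some Hilbert globalization.

Let $\beta\in C_c^\infty(\lf)$ be supported within distance $1$ of $e$ and such that $\Op_T^\lf(\beta)$ is not $O(T^{-\infty})$ on that globalization. The support of $\beta$ may be taken as close to $e$ as we wish. Set
\[
J_T=\Op_T^\lf(\beta)J,\qquad w_T(b)=\|J_T\Op_T(b)\| .
\]
Then $J_T$ is invariant under $\exp\n$ and $J_T\pi(a_t)=\e^{t\mu}J_T$. Lemma \ref{carry} 3., for $\n$ and for $\lf$, shows that $J_Tv_T=O(T^{-\infty})$ if $v_T$ is carried by a set that misses $\supp\beta+\n$.

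We assert that there is $R_0$, independent of $\beta$, such that $w_T(b)$ is not $O(T^{-\infty})$ if $b\in C_c^\infty(\g)$ equals $1$ on the ball of radius $R_0$. Choose a Sobolev norm with $\|Jv\|\leq C\|v\|_k$. By Lemma \ref{carry} 1.\ and the open mapping theorem there are $N$ and $v_T$ with $\|v_T\|_{k+1}\leq1$ and $\|J_Tv_T\|\geq T^{-N}$ along a sequence $T\rightarrow\infty$. Let $\psi$ and $\bar\psi$ be test functions of integral $1$ on $\exp\n$ and $\exp\theta\n$. Then
\begin{equation}\label{contract}
\|\pi(a_{-t})\pi(\bar\psi)\pi(a_t)v-v\|_k\leq C\e^{-ct}\|v\|_{k+1}.
\end{equation}
Take $t$ to be a large multiple of $\log T$. Then $u_T=\pi(a_t)v_T$ is polynomially bounded and $J_T\pi(\bar\psi)u_T$ is not $O(T^{-\infty})$. Fix $\beta'\in C_c^\infty(\lf)$ equal to $1$ within distance $2$ of $e$. Up to $O(T^{-\infty})$ the vector $J_T\pi(\bar\psi)u_T$ is $J_T$ applied to $\pi(\psi)\Op_T^\lf(\beta')\pi(\bar\psi)u_T$. This family is carried by a fixed ball (Lemma \ref{carry} 4.), which proves the assertion.

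Increase $R_0$ so that $|\exp(Y)\xi|<R_0$ whenever $|\xi-e|\leq2$ and the homogeneous components of $Y\in\n$ have norm at most $1$. Fix $b$ as in the assertion with $0\leq b\leq1$ and support in the ball of radius $R$. Let $t$ be large and set
\[
\mathcal{B}=e+a_t\{y\in\n\mid|y|\leq R\}.
\]
In the unit ball of $\g_{-j}$ choose a maximal set whose images under $\ad e$ are $3R\e^{-jt}$--separated. The sums of one element from each of these sets are elements $Y^1,\dots,Y^q$ of $\n$, and $q\geq c\,\e^{2t\sigma(X,e)}$.

The sets $\exp(Y^i)\mathcal{B}$ are disjoint. Indeed, let $Y,Y'$ be two of the $Y^i$ and suppose that $\exp(Y)(e+y)=\exp(Y')(e+y')$ with $e+y,e+y'\in\mathcal{B}$. Let $j$ be least such that $(Y,y)$ and $(Y',y')$ have different components in $\g_{-j}$. Then $[Y_j-Y_j',e]=y_j'-y_j$ has norm at most $2R\e^{-jt}$. So $Y_j=Y_j'$ and $y_j=y_j'$, which is a contradiction.

Choose $0\leq b_1\leq1$, equal to $1$ near $\mathcal{B}$, with support so close to $\mathcal{B}$ that its $q$ translates are still disjoint. Then take $\supp\beta$ so close to $e$ that $b_1=1$ near $a_t(\supp b)\cap(\supp\beta+\n)$. For large $T$ the identity $J_T=\e^{-t\mu}J_T\pi(a_t)$ gives
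\[
w_T(b)\leq2\e^{-t\re\mu}\|\pi(a_t)\|\,w_T(b_1)+O(T^{-\infty}).
\]
If $\|u\|=1$ set $v=\sum_i\pi(\exp Y^i)\Op_T(b_1)u$. The summands become orthogonal as $T\rightarrow\infty$, so $\|v\|\leq Cq^{1/2}$ with $C$ independent of $t$. Also $v$ is carried by a set near which $b=1$, and $J_Tv=qJ_T\Op_T(b_1)u$. Hence
\[
w_T(b_1)\leq Cq^{-1/2}w_T(b)+O(T^{-\infty}).
\]
Since $w_T(b)$ is not $O(T^{-\infty})$ we must have $2C\e^{-t\re\mu}\|\pi(a_t)\|q^{-1/2}\geq1$.
\end{proof}

\section{A flow on $G/K$}\label{flow}

For $\xi\neq0$ set $\varphi_\xi(go)=\log|g^{-1}\xi|$. Along a geodesic $2\varphi_\xi$ is the logarithm of a sum of real exponentials with positive coefficients. So $\varphi_\xi$ is convex, and $|\nabla\varphi_\xi|\leq C_0$. Let $\Phi_t^\xi$ be the flow of $-\nabla\varphi_\xi$. It depends only on the ray through $\xi$. Up to sign, $\nabla\varphi_\xi(o)=[\xi,\theta\xi]/|\xi|^2$, which is bounded away from $0$ on $\mathcal{N}-\{0\}$. We can therefore fix $t_*$ such that $\varphi_\xi$ drops by at least $\log2$ in time $t_*$ whenever $\xi$ is nilpotent.

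Let $z(x,\xi)$ be the point obtained from $x$ by following $\Phi^\xi$ for time $t_*$, but stopping as soon as $\varphi_\xi\leq0$. Set $z(x,0)=x$. Clearly $z(gx,g\xi)=gz(x,\xi)$ and $d(x,z(x,\xi))\leq C_0t_*$. Also $z(o,\xi)=o$ if $|\xi|\leq1$, and $z(o,\xi)$ depends only on the ray through $\xi$ if $|\xi|$ is large.

\begin{lemma}\label{lip}
The maps $\Phi_t^\xi$ ($t\geq0$) and $z(\cdot,\xi)$ do not increase distances. If $|\xi-\xi'|\leq\varrho(1+|\xi|)$ then $d(z(o,\xi),z(o,\xi'))\leq C\varrho^{1/2}$.
\end{lemma}

\begin{proof}
Let $x_t$ be a stopped flow line for $\xi$ and let $F=\max(\varphi_\xi,0)$. By convexity $\frac12\frac{d}{dt}d(x_t,y)^2\leq F(y)-F(x_t)$ for each $y$. If $x_t',F'$ belong to $\xi'$ then
\[
\tfrac12\tfrac{d}{dt}d(x_t,x_t')^2\leq(F-F')(x_t')-(F-F')(x_t).
\]
The right side is $0$ if $\xi=\xi'$. It is $O(\varrho)$ on bounded sets if $\varrho$ is small. The flow without stopping is treated in the same way.
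\end{proof}

Every nilpotent orbit contains an element, $e$, that belongs to an $\mathfrak{sl}_2$--triple $(e,h,f)$ with $f=-\theta e$. We call such a triple \emph{standard}, and we allow $e=h=f=0$. Let $\p_e$ be the centralizer of $e$ in $\p$. It commutes with the triple and is orthogonal to $h$. The set $S_e=\exp(\p_e+\mathbb{R}h)o$ is the orbit of $o$ under the $\theta$--stable group generated by $\exp\mathbb{R}h$ and the centralizer of the triple. If $e\neq0$ then a direct calculation gives $\Phi_t^e(o)=\exp(th')o$ with $h'=2h/|h|^2$.

\begin{lemma}\label{converge}
If $e\neq0$ and $x\in S$ then $\exp(-th')\Phi_t^e(x)$ converges to a point of $S_e$ as $t\rightarrow\infty$.
\end{lemma}

\begin{proof}
Since $\exp(th')$ rescales $e$ it commutes with the flow. So the maps $\Psi_t=\exp(-th')\Phi_t^e$ form a semigroup. They do not increase distances and they fix the points of $S_e$. Thus $\Psi_tx$ is bounded and $\varphi_e(\Phi_t^ex)=-t|h'|^2+O(1)$. The speed of a flow line does not increase, so it tends to $|h'|$. Hence $|\nabla\varphi_e(y)|=|h'|$ if $y$ is a limit point of $\Psi_tx$.

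Write $y=u\exp(Y)o$ with $Y\in\p$, $[h,Y]=0$ and $\log u$ in the sum of the positive eigenspaces of $\ad h$. The curve $u\exp(Y+th')o$ has speed $|h'|$. The derivative of $\varphi_e$ along it is at most $-|h'|^2$, with equality only if $ue=e$. Therefore $ue=e$ and the initial velocity of the curve is $-\nabla\varphi_e(y)$. It follows that $t\mapsto\log|\exp(-tY)e|$ has derivative $-B(h',Y)$ at $t=1$, as it does at $t=0$. This forces $e$ to be an eigenvector of $\ad Y$, that is, $Y\in\p_e+\mathbb{R}h$. Now
\[
\Psi_ty=\exp(-th')u\exp(th')\exp(Y)o\rightarrow\exp(Y)o .
\]
So this fixed point is also a limit point of $\Psi_tx$, and hence it is the limit.
\end{proof}

\section{A norm that is constant along the flow}\label{norm}

Start with a Hilbert globalization of $V$ such that $\|\pi(g)\|\leq\e^{A|g|}$. Call its norm $p_{k_0}$, with $k_0$ a large integer to be chosen. We will define $K$--invariant Hilbert norms $p_k$, $k\geq k_0$, on the same space. If $x=go$ write $p_k^x(v)=p_k(\pi(g)^{-1}v)$. Set $T_k=2^k$ and $\rho_k=T_k^{-\delta/4}$.

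Suppose that $p_k$ is defined and take $T=T_k$. Cover a large ball in $\g$ by balls of radius $\eps$, and its complement by truncated cones of aperture $\eps$. Let $\sum b_i^2=1$ be a subordinate partition by $O(\eps^{-\dim G})$ real slow functions. By Lemma \ref{lip} there are $z_i\in S$ with $d(z(o,\xi),z_i)\leq C\rho_k^2$ for $\xi\in\supp b_i$. Let $\psi_k$ be a bi-$K$--invariant probability density on $G$, supported in $|u|\leq\rho_k$, with $\|\psi_k(g\,\cdot)-\psi_k\|_1\leq C|g|/\rho_k$. Set
\[
q^g(v)^2=\sum_ip_k^{z_i}\big(\Op_{T_k}(b_i)\pi(g)^{-1}v\big)^2,\qquad p_{k+1}(v)^2=\int_G\psi_k(u)\,q^u(v)^2du .
\]
Let $m_k(t)$ be the supremum of $\log\|\pi(g)\|$, relative to $p_k$, over $|g|\leq t$. It is subadditive. The constants in the next lemma do not depend on $k$ or $k_0$.

\begin{lemma}\label{step}
If $k_0$ is large then $C^{-1}p_k\leq p_{k+1}\leq Cp_k$, and $m_k(t)\leq Ct^{1/2}$ for $t\leq1$. Suppose that $x$ lies in a fixed bounded set, that $b$ is slow and that $d(z(x,\xi),y)\leq\varrho\leq C$ on $\supp b$. Then, with $F=\Op_{T_k}(b)$,
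\begin{equation}\label{local}
|p_{k+1}^x(Fv)-p_k^y(Fv)|\leq C(\varrho^{1/2}+T_k^{-c})\,p_k(v).
\end{equation}
\end{lemma}

\begin{proof}
We first prove by induction that
\[
(\ast)\qquad m_k(\tfrac12)\leq A+1,\qquad m_k(t)\leq C_1t/\rho_k ,
\]
with $C_1$ depending only on $G$ and $A$. Assume $(\ast)$ up to $k$. For $z$ in a bounded set the norms $p_k^z$ are uniformly equivalent, and Lemma \ref{calc} applies to them with $\Lambda=CC_1/\rho_k$. So (\ref{orth}) holds for them, and $q^1$ is uniformly equivalent to $p_k$. If $|g|\leq2$ then, up to $O(T_k^{-1/4})p_k(v)^2$,
\[
q^1(v)^2=\sum_{i,j}p_k^{z_i}\big(\Op_{T_k}(b_i\cdot gb_j)v\big)^2,\qquad q^g(v)^2=\sum_{i,j}p_k^{gz_j}\big(\Op_{T_k}(b_i\cdot gb_j)v\big)^2 .
\]
If $\xi\in\supp(b_i\cdot gb_j)$ then $z_i$ and $gz_j$ are within $C\rho_k^2$ of $z(o,\xi)$ and $z(go,\xi)$ respectively. So $d(z_i,gz_j)\leq|g|+C\rho_k^2$ by Lemma \ref{lip}. Hence
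\begin{equation}\label{qg}
q^g\leq\exp\big(m_k(|g|)+CC_1\rho_k\big)\,q^1 .
\end{equation}
In particular $q^g\leq\e^{4A+5}q^1$ if $k_0$ is large. Together with the estimate for $\psi_k$ this gives the second half of $(\ast)$ for $k+1$, with a constant that depends only on $G$ and $A$. This determines $C_1$. If $g\in\exp\p$ then $|u^{-1}gu|\leq\e^{C_0|u|}|g|$. So comparing $q^{gu}$ with $q^u$ by (\ref{qg}) gives $m_{k+1}(t)\leq m_k(\e^{C_0\rho_k}t)+C\rho_k$ for $t\leq1$. Iterating,
\[
m_{k+1}(t)\leq m_i(2t)+C\rho_i,\qquad k_0\leq i\leq k+1,\quad t\leq\tfrac12 .
\]
With $i=k_0$ this completes the induction.

If we take $\rho_i$ as close to $t^{1/2}$ as possible in the last inequality we get $m_k(t)\leq Ct^{1/2}$ for $t\geq\rho_k^2$. For smaller $t$ this follows from $(\ast)$. Finally, (\ref{qg}) now shows that $p_{k+1}^{go}=(1+O(\rho_k^{1/2}))q^g$. In $q^g(Fv)$ only the $j$ with $b\cdot gb_j\neq0$ matter, and for those $d(gz_j,y)\leq\varrho+C\rho_k^2$. So (\ref{local}) follows from (\ref{orth}).
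\end{proof}

Taking $b=\chi$ and $x=y=o$ in (\ref{local}) we obtain
\begin{equation}\label{cauchy}
|p_{k+1}(v)-p_k(v)|\leq CT_k^{-c}p_k(v)+CT_k^{C}\,p_{k_0}\big(v-\Op_{T_k}(\chi)v\big).
\end{equation}
If $v\in\overline V$ then, by Taylor's formula, the last term is at most $T_k^{-1}$ times a fixed Sobolev norm of $v$. So the $p_k$ converge on $\overline V$ to a continuous Hilbert seminorm, $p$, that satisfies the estimate in the definition of a regular norm.

Choose a finite set of $K$--types that meets every composition factor of $V$. If $k_0$ is large then (\ref{cauchy}) shows that $p$ is a norm on the sum of the corresponding isotypic components. The kernel of $p$ is closed and invariant, so it is $0$. The completion is therefore a Hilbert globalization of $V$ with a regular norm. \emph{From now on $(\pi,H)$ denotes this globalization and $\|\cdot\|=p$.}

\begin{proposition}\label{const}
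Let $\xi\in\mathcal{N}-\{0\}$, $t\geq0$ and $go=\Phi_t^\xi(o)$. If $b$ is slow and supported within distance $\varrho\leq1$ of $\xi$, and $F=\Op_T(b)$, then
\[
\big|\,\|\pi(g)^{-1}Fv\|-\|Fv\|\,\big|\leq C(\varrho^{1/4}+T^{-c})\|v\| .
\]
\end{proposition}

\begin{proof}
Fix $b'\in C_c^\infty(\g)$ equal to $1$ on a ball that contains the supports of $b$ and $g^{-1}b$. Set $F'=\Op_T(b')$. Choose $l$ so that $T_l/T$ is large but bounded. For $k\geq l$, Lemma \ref{carry} 4.\ shows that the last term in (\ref{cauchy}), for the vector $F'v$, is $O(T_k^{-1})p(v)$. Summing over $k\geq l$,
\[
|p(F'v)-p_l(F'v)|\leq CT^{-c}p(v).
\]
In particular $p_l(F'v)\leq Cp(v)$. Let $w=FF'v$. Relative to both $p$ and $p_l$, the vectors $w$ and $\pi(g)^{-1}w$ are fixed by $F'$ up to $O(T^{-c})p(v)$. So $p$ and $p_l$ agree on these two vectors up to such an error. Also $p(w-Fv)=O(T^{-c})p(v)$. Thus it is enough to compare $p_l^o(w)$ with $p_l^{go}(w)$.

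Choose $l'<l$ with $l-l'$ bounded and $T_{l'}<|g^{-1}T\xi|$. Apply the maps $z(\cdot,T\xi/T_k)$ for $k=l-1,\dots,l'$ in succession. By the choice of $t_*$ they carry both $o$ and $go$ to the point, $y$, of their common flow line at which $\varphi_{T\xi}=\log T_{l'}$. A bounded number of applications of (\ref{local}) and Lemma \ref{lip} now shows that both numbers are within $C(\varrho^{1/4}+T^{-c})p(v)$ of $p_{l'}^y(w)$.
\end{proof}

\section{Local growth}\label{localgrowth}

Set
\[
\nu_T(g,\xi)=\big\|\pi(g)\Op_T\big(\chi((\cdot-\xi)/\eps)\big)\big\|,\qquad\nu(g,\xi)=\limsup_{T\rightarrow\infty,\ \xi'\rightarrow\xi}\nu_T(g,\xi').
\]
Let $b$ be slow with bounded support, $F=\Op_T(b)$ and $\e^{C_0|g|}\leq\eps^{-1/20}$. Then
\begin{equation}\label{patch}
\|\pi(g)Fv\|\leq\sup_{\xi\in\supp b}\nu_T(g,\xi)\,\|Fv\|+C\e^{C|g|}T^{-c}\|v\| .
\end{equation}
To see this take $\sum b_i^2=1$ on $\supp b$, with supports of diameter less than $\eps/2$. Apply (\ref{orth}) to $Fv$ with the $b_i$ and to $\pi(g)Fv$ with the $gb_i$, and compare the two sums term by term.

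\begin{lemma}\label{nu}
The function $\nu$ is upper semicontinuous and has the following properties.

1. $\nu(g_1g_2,\xi)\leq\nu(g_1,g_2\xi)\nu(g_2,\xi)$, and $\nu(g,\lambda\xi)=\nu(g,\xi)$ for $\lambda>0$.

2. $\nu(g,\xi)\leq\|\pi(g)\|=\nu(g,0)$, and $\nu(g,\xi)=0$ if $\xi\notin\mathcal{N}$.

3. If $\xi\in\mathcal{N}-\{0\}$ and $go=\Phi_t^\xi(o)$, $t\geq0$, then $\nu(g^{-1},\xi)\leq1$ and $\nu(g,g^{-1}\xi)\leq1$.
\end{lemma}

\begin{proof}
1.\ follows from (\ref{patch}). For 2.\ note that $\Op_T(\chi(\cdot/\eps))\rightarrow1$ strongly, and that $\WF(V)\subset\mathcal{N}$. 3.\ follows from Proposition \ref{const}. Semicontinuity in $\xi$ is built into the definition. Joint semicontinuity follows from 1., 2.\ and the regularity of the norm.
\end{proof}

Let $(e,h,f)$ be a standard triple and let $X\in\p_e$, $|X|=1$. By subadditivity
\[
r(X,e)=\lim_{s\rightarrow\infty}s^{-1}\log\nu(a_s,e)=\inf_{s>0}s^{-1}\log\nu(a_s,e)
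\]
exists. It may be $-\infty$.

\begin{lemma}\label{reduce}
If $r>0$ and $r(X,e)<r$ for all unit vectors $X\in\p_e$ then $\nu(g,\xi)\leq C\e^{r|g|}$ for all $g\in G$ and all $\xi\in Ge$.
\end{lemma}

\begin{proof}
For each unit vector $X\in\p_e$ there is $s$ with $\nu(\exp sX,e)<\e^{rs}$, and this inequality persists near $X$. Compactness and subadditivity give $\nu(\exp Y,e)\leq C\e^{r|Y|}$ for $Y\in\p_e$. If $e=0$ we are done.

Otherwise set $D(g_1o,g_2o)=\nu(g_2^{-1}g_1,g_1^{-1}e)$. We must show that $D(x,y)\leq C\e^{rd(x,y)}$. By Lemma \ref{nu} we have $D(x,z)\leq D(x,y)D(y,z)$, and $D$ is unchanged if either argument is moved along $\Phi^e$. It is also unchanged if both arguments are moved by an element of $G$ that multiplies $e$ by a positive scalar. So Lemmas \ref{lip} and \ref{converge} give $D(x,y)\leq D(x_0,y_0)$ with $x_0,y_0\in S_e$ and $d(x_0,y_0)\leq d(x,y)$. Finally $D(x_0,y_0)=\nu(\exp(Y+sh),e)=\nu(\exp Y,e)$ for some $s$ and some $Y\in\p_e$ with $|Y|\leq d(x_0,y_0)$.
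\end{proof}

Write $\g^e,\g^f$ for the centralizers of $e,f$. The rest of this section and the next are devoted to the inductive step.

\begin{theorem}\label{induct}
Let $X\in\p_e$, $|X|=1$. Assume that for each $r>r(V)$ there is $C$ such that $\nu(a_s,e+\eta)\leq C\e^{rs}$ for $s\geq0$ and $0\neq\eta\in\g^f$. Then $r(X,e)\leq r(V)$.
\end{theorem}

Fix $r_1>r(V)$ and $r_2>\max(r_1,r(X,e))$. The errors in the calculus that involve $a_s$ are all $O(\e^{Cs}T^{-c})$, where the exponents $C,c$ depend only on $H$, $e$ and $X$. We fix $c_1>0$, independent of $r_1$ and $r_2$, so small that for
\begin{equation}\label{range}
0\leq s\leq c_1\log T
\end{equation}
these errors are $O(T^{-c})$, with a new $c$, and $\e^{C_0s}\leq\eps^{-1/20}$. We assume (\ref{range}) in the lemmas that follow, and that $T$ is large.

Let $\w=[f,\g]$. Then $\g=\w\oplus\g^e=\g^f\oplus[e,\g]$ and $\w^\perp=\g^f$ relative to $B$. Each $\xi$ near $e$ is uniquely of the form $\exp(w)(e+\eta(\xi))$ with $w\in\w$ and $\eta(\xi)\in\g^f$ small. The map $\xi\mapsto\eta(\xi)$ commutes with $a_s$ as long as the orbit stays near $e$. Set
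\[
d=\exp(-\tfrac{\log2}{2}h),\qquad\Delta=2\Ad(d).
\]
Then $d$ commutes with $a_s$, $\Delta e=e$ and $|\Delta\eta|\geq2|\eta|$ on $\g^f$. Also
\[
\pi(d)\Op_T(b)\approx\Op_{T/2}(b\circ\Delta^{-1})\pi(d).
\]
Proposition \ref{const} applies with $\xi=e$ and $g=d^{-1}$. (If $e=0$ then $d=1$ and its conclusion is trivial.)

\begin{lemma}\label{descend}
If $\e^{C_0s}|\xi-e|$ is sufficiently small then there is $\xi'$ with $|\xi'-e-\Delta\eta(\xi)|\leq C\eps$ and
\[
\nu_T(a_s,\xi)\leq\nu_{T/2}(a_s,\xi')+C\e^{Cs}|\xi-e|^{1/4}+CT^{-c}.
\]
\end{lemma}

\begin{proof}
We ignore errors of the stated size. Write $\xi=u(e+\eta(\xi))$ and let $F$ be the operator with symbol $u^{-1}\chi((\cdot-\xi)/\eps)$. Both $u$ and $a_sua_{-s}$ are within $C\e^{C_0s}|\xi-e|$ of $1$. So regularity gives $\nu_T(a_s,\xi)\leq\|\pi(a_s)F\|$. By Proposition \ref{const}, $\|\pi(a_s)Fv\|=\|\pi(a_s)\pi(d)Fv\|$ and $\|\pi(d)Fv\|\leq\|v\|$. Finally $\pi(d)F\approx\Op_{T/2}(b)\pi(d)$ with $b$ supported within $C\eps$ of $e+\Delta\eta(\xi)$. Now apply (\ref{patch}).
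\end{proof}

Iterating the lemma produces a sequence of points, $\xi_0=\xi,\xi_1,\dots$, at the scales $T,T/2,\dots$. We call it a \emph{descent}, and we write $\eps_j$ for the value of $\eps$ at the $j$th scale.

\begin{lemma}\label{shell}
There is $\eps_*>0$ with the following property. If $b$ is slow, $|b|\leq1$ and $|\xi-e|\leq\eps_*\e^{-C_0s}$ on $\supp b$ then
\[
\|\pi(a_s)\Op_T(b)\|\leq C\e^{r_2s}.
\]
If in addition $|\eta(\xi)|\geq\eps^{4/5}$ on $\supp b$ then $r_2$ may be replaced by $r_1$.
\end{lemma}

\begin{proof}
Fix $\ell$ so large that $\nu(a_\ell,e)<\e^{r_2\ell}$ and $\nu(a_\ell,e+\eta)<\e^{r_1\ell}-1$ for $0\neq\eta\in\g^f$. If $\eps_*$ is small then $\nu_T(a_\ell,\xi)\leq\e^{r_2\ell}$ for $|\xi-e|\leq\eps_*$. We assert that $\nu_T(a_\ell,\xi)\leq\e^{r_1\ell}$ if in addition $|\eta(\xi)|\geq\eps^{9/10}$.

Indeed, along a descent from such a point $|\eta(\xi_{j+1})|\geq\frac32|\eta(\xi_j)|$. Stop at the first $j\geq1$ with $|\eta(\xi_j)|\geq\eps_*$. Then $j\leq3\delta\log T$, so the scale is still at least $T^{1/2}$. The errors form geometric series, and their sum is $O(\eps_*^{1/4})+o(1)<1$. The point $\xi_j$ is within $o(1)$ of the compact set $\{e+\eta\mid\eps_*\leq|\eta|\leq C\eps_*\}$, on which $\nu(a_\ell,\cdot)<\e^{r_1\ell}-1$. This proves the assertion.

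The supports of the functions $a_{i\ell}b$, $0\leq i\ell\leq s$, lie in the regions just considered. So the lemma follows by applying (\ref{patch}) repeatedly with $g=a_\ell$.
\end{proof}

\begin{lemma}\label{finite}
If $s$ is large then there are $T\in[\e^{s/c_1},2\e^{s/c_1}]$ and $\xi$ with $|\xi-e|\leq C\eps^{3/4}$ such that $\nu(a_s,e)\leq\nu_T(a_s,\xi)+C\e^{r_1s}$.
\end{lemma}

\begin{proof}
There are arbitrarily large $T^*$, and $\xi_0$ arbitrarily close to $e$, with $\nu_{T^*}(a_s,\xi_0)\geq\nu(a_s,e)-1$. Descend from $\xi_0$. Stop at the first $j\geq0$ for which either $|\eta(\xi_j)|\geq\eps_j^{3/4}$ or the scale is at most $2\e^{s/c_1}$. For $1\leq i\leq j$ we have $|\xi_i-e|\leq C\eps_i^{3/4}$. So the sum of the errors is bounded, however many steps there are. In the first case Lemma \ref{shell} bounds the last term of the descent by $C\e^{r_1s}$. In the second case take $\xi=\xi_j$.
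\end{proof}

\section{Removing the oscillator representation}

Keep the notation of the previous section. The form $\omega(Y,Y')=B(e,[Y,Y'])$ has radical $\g^e$ and is symplectic on $\w$. Let $\phi$ be a Gaussian function on $\vf=\w$ or on $\vf=\g$, and regard $\phi\,dY$ as a measure on $\g$. The twisted convolution, $\phi\natural\phi'$, is the image of $\e^{i\omega(Y,Y')/2}\phi(Y)\phi'(Y')dY\,dY'$ under addition. Set
\[
\pi_T(Y)=\pi(\exp(Y/\sqrt T)),\qquad U_T^\xi(\phi)=\int_\vf\phi(Y)\e^{-i\sqrt TB(\xi,Y)}\pi_T(Y)\,dY .
\]
The Gaussians that occur are fixed ones distorted by at most $C\e^{C_0s}$, and their twisted convolutions. So the region $|Y|>T^{1/4}$ contributes $O(T^{-\infty})$.

\begin{lemma}\label{heis}
Let $F=\Op_T(b)$ with $b$ slow and supported within $\eps^{1/10}$ of $e$. The following hold uniformly in $\xi\in\g$.

1. $U_T^\xi(\phi)F\approx FU_T^\xi(\phi)$. If $\phi$ is real and even then $U_T^\xi(\phi)^*\approx U_T^\xi(\phi)$.

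2. $U_T^\xi(\phi)U_T^\xi(\phi')F\approx U_T^\xi(\phi\natural\phi')F$.

3. If $b$ vanishes on $\xi+\vf^\perp$ then $U_T^\xi(\phi)F\approx0$.
\end{lemma}

\begin{proof}
Let $|Y|,|Y'|\leq T^{1/4}$. Up to $O(T^{-c}(1+|Y|+|Y'|)^3)$ we have
\begin{equation}\label{weyl}
\begin{gathered}
\pi_T(Y)F=F\pi_T(Y),\qquad\pi_T(Y)^*=\pi_T(-Y),\\
\pi_T(Y)\pi_T(Y')F=\e^{i\omega(Y,Y')/2}\pi_T(Y+Y')F .
\end{gathered}
\end{equation}
The first relation follows from Lemma \ref{calc} 2.\ and the second from regularity. For the third, Lemma \ref{calc} 3.\ gives $T^{-1}\pi(Z)F=iB(e,Z)F+O(|Z|T^{-c})$. Integrating, $\pi(\exp(Z/T))F=\e^{iB(e,Z)}F+O(|Z|T^{-c})$ for $|Z|\leq T$. Now use the Campbell-Hausdorff formula. Parts 1.\ and 2.\ follow from (\ref{weyl}).

If $Z\in\vf$ then integration by parts in the direction $Z$ gives $U_T^\xi(\phi)(T^{-1}\pi(Z)-iB(\xi,Z))F=O(T^{-1/2}|b|_m)$. This holds for any $b$ supported in a fixed ball. If $b$ vanishes on $\xi+\vf^\perp$ then $b=\sum B(\cdot-\xi,Z_i)b_i$ with $Z_i\in\vf$, $b_i$ supported in a fixed ball and $|b_i|_m\leq C|b|_{m+1}$. This proves 3.
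\end{proof}

Let $g=a_sd^j$ with $j=0$ or $1$. It acts on $\g^f$ by $2^j\Ad(g)$. It acts on $\w$ by $2^{-j/2}\Ad(g)$, which preserves $\omega$. Choose a symplectic basis of $\w$ consisting of joint eigenvectors of $\ad X$ and $\ad h$. In the corresponding Schr\"odinger representation these symplectic maps are implemented by commuting unitary dilations, $\hat g$. Let $\Omega$ be the standard Gaussian unit vector, let $P_g$ be the projection onto $\hat g\Omega$ and set $\gamma(g)=\langle\hat g\Omega,\Omega\rangle>0$. Then
\begin{equation}\label{proj}
P_1P_gP_{gg'}=\frac{\gamma(g)\gamma(g')}{\gamma(gg')}P_1P_{gg'},\qquad P_gP_1P_g=\gamma(g)^2P_g .
\end{equation}
If the eigenvalues of $\ad X$ on $\w$ are listed in pairs as $\pm x_i$ then
\begin{equation}\label{gamma}
\gamma(a_s)=\prod_i(\cosh sx_i)^{-1/2}\geq\e^{-s\sigma(X,e)} .
\end{equation}
The Schr\"odinger representation is faithful on the twisted convolution algebra of $\w$, and $P_g$ is the image of a positive even Gaussian, $\phi_g$. So the $\phi_g$ are idempotents that satisfy (\ref{proj}). Set $E_T^g=U_T^e(\phi_g)$ and $E_T=E_T^1$. A change of variables gives
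\[
\pi(g)E_T=E_{T'}^g\,\pi(g),\qquad T'=2^{-j}T .
\]

Let $\psi$ be a function on $\g^f$ with $|\psi|\leq1$ and support in $|\eta|\leq\eps^{1/5}$. For $\zeta\in[e,\g]$ put $\tilde\psi(e+\eta+\zeta)=\psi(\eta)\chi(\zeta/\eps)$, and assume that $\tilde\psi$ is slow. Define
\[
Z_T(\psi)=E_T\Op_T(\tilde\psi),\qquad R_T(g,\psi)=\gamma(g)^{-1}E_{T'}\,\pi(g)Z_T(\psi).
\]

\begin{lemma}\label{R}
1. $\|Z_T(\psi)\|\leq1+O(T^{-c})$ and $\|R_T(g,\psi)v\|=\|\pi(g)Z_T(\psi)v\|+O(T^{-c})\|v\|$.

2. If $g$, $g'$ and $g'g$ are all of the form above then
\[
R_{T'}(g',\psi')R_T(g,\psi)\approx R_T(g'g,(\psi'\circ g)\psi).
\]
\end{lemma}

\begin{proof}
Move the group elements to the right. By Lemma \ref{heis} the operators $E^g$ may then be treated as self-adjoint, as commuting with the cutoffs, and as multiplying like the $P_g$. So 1.\ follows from $P_1^2=P_1$ and the second formula in (\ref{proj}). Part 2.\ follows from the first formula, once we note that by Lemma \ref{heis} 3.\ only the restriction of a cutoff to $e+\g^f$ matters.
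\end{proof}

The next lemma says that nothing is lost by looking only at the range of $E_T$.

\begin{lemma}\label{vacuum}
If $|\xi_0-e|\leq C\eps^{3/4}$ and $\psi=1$ on the ball of radius $\eps^{2/3}$ then $\nu_T(a_s,\xi_0)\leq C\|R_T(a_s,\psi)\|+O(T^{-c})$.
\end{lemma}

\begin{proof}
Let $b=\chi((\cdot-\xi_0)/\eps)$ and $F=\Op_T(b)$. Let $\phi$ be the product of $\phi_1$ with a positive even Gaussian on $\g^e$, and write $U^\xi=U_T^\xi(\phi)$. Normalize $d\xi$ so that $\int\e^{-i\sqrt TB(\xi,Y)}d\xi$ is the delta function. Fourier inversion and (\ref{weyl}) give
\[
\int_\g U^\xi(U^\xi F)U^\xi d\xi\approx(\phi\natural\phi\natural\phi)(0)\,F ,
\]
and the constant is positive. The Plancherel theorem for $H$--valued functions gives $\int\|U^\xi v\|^2d\xi\leq C\|v\|^2$. Since $\Ad(a_s)$ preserves volume, the same estimate holds for the adjoints of the operators $\pi(a_s)U^\xi\pi(a_s)^{-1}=U_T^{a_s\xi}(a_s\phi)$. By the Schwarz inequality
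\[
\|\pi(a_s)F\|\leq C\sup_\xi\|\pi(a_s)U^\xi F\|+O(T^{-c}).
\]
If $\xi\notin\supp b$ then $U^\xi F\approx0$. Otherwise $\xi=u(e+\eta)$ with $u$ within $C\eps^{3/4}$ of $1$. Put $F'=\Op_T(u^{-1}b)$. We have $E_T=U_T^{e+\eta}(\phi_1)$ and $\phi_1\natural\phi=\phi$. So Lemma \ref{heis} gives
\[
\pi(u)^{-1}U^\xi F\pi(u)\approx U^{e+\eta}F'\approx E_TF'U^{e+\eta}\approx Z_T(\psi)F'U^{e+\eta}.
\]
As $a_sua_{-s}$ is bounded, $\|\pi(a_s)U^\xi F\|\leq C\|\pi(a_s)Z_T(\psi)\|+O(T^{-c})$. Now apply Lemma \ref{R} 1.
\end{proof}

\begin{proof}[Proof of Theorem \ref{induct}]
Write $\sigma=\sigma(X,e)$ and choose $\lambda$ with $r(V)<\lambda+\sigma<r_1$. By the definition of $r(V)$, $e\notin\WF(V_{X,\mu})$ if $\re\mu\geq\lambda$. So Lemma \ref{coef} applies. Let $F_0$ and $C_2$ be as in that lemma. Fix an integer $n\geq2$ with
\[
C_2/c_1+n(\lambda+\sigma)\leq nr_1 .
\]
Note that $n$ does not depend on $r_2$. Let $t$ be large. For $T\geq\e^{t/c_1}$ set
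\[
\psi_T=\chi(\cdot/\eps^{1/2}),\qquad A_T=R_T(a_t,\psi_T),\qquad D_T=R_T(d,\chi(\cdot/\eps^{1/4})),
\]
and put $M=\e^{(r_1+(n-1)r_2)t}$. Lemmas \ref{R} and \ref{shell} give $\|A_T\|\leq C\e^{r_2t}$. We estimate $A_T^n$ in three ranges of $T$.

(a) Take $s=nt$ in Lemma \ref{finite}. For the scale $T$ that it provides, Lemma \ref{R} gives $A_T^n\approx R_T(a_{nt},\psi)$ with $\psi=\prod_{i<n}\psi_T\circ a_{it}$. This function equals $1$ on the ball of radius $\frac12\eps^{11/20}$. So Lemma \ref{vacuum} gives
\[
\nu(a_{nt},e)\leq C\|A_T^n\|+CM\quad\text{for some }T\in[\e^{nt/c_1},2\e^{nt/c_1}].
\]

(b) Let $T\geq2\e^{t/c_1}$. By Lemma \ref{R},
\[
D_TA_T\approx R_T(a_td,\psi_T),\qquad A_{T/2}D_T\approx R_T(a_td,\psi_{T/2}\circ\Delta).
\]
The function $\psi_T-\psi_{T/2}\circ\Delta$ vanishes for $|\eta|\leq c\eps^{1/2}$. So the second part of Lemma \ref{shell} gives
\[
\|D_TA_T-A_{T/2}D_T\|\leq C\e^{r_1t},\quad\text{and hence}\quad\|D_TA_T^n-A_{T/2}^nD_T\|\leq CM .
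\]
Lemma \ref{R} 1.\ and Proposition \ref{const} show that $\|D_T\|\leq1+O(T^{-c})$ and $\|D_TA_Tv\|=\|A_Tv\|+O(T^{-c})\|v\|$. Therefore
\[
\|A_T^n\|\leq(1+CT^{-c})\|A_{T/2}^n\|+CM .
\]

(c) Let $\e^{t/c_1}\leq T\leq2\e^{t/c_1}$. Since $A_T\approx F_0A_T\approx A_TF_0$ we have $\|A_T^n\|\leq\|F_0A_T^nF_0\|+CM$. Up to $O(T^{-\infty})$ the operators $E_T$ and $\Op_T(\tilde\psi_T)$ are given by measures of bounded mass that are supported within $T^{-1/4}$ of $1$. So, up to $O(T^{-\infty})$, the operator $\gamma(a_t)^nA_T^n$ is the integral of $\pi(u_na_tu_{n-1}\cdots a_tu_0)$ against a measure of bounded mass, with all the $u_i$ close to $1$.

Such a product equals $u'a_{nt}u$ with $u,u'$ close to $1$, uniformly in $t$. Indeed, an element close to $1$ is a product $xl\bar x$ of elements of $\exp\n$, $L$ and $\exp\theta\n$ that are close to $1$, and
\[
a_{it}\,xl\bar x\,a_t=(a_{it}xa_{-it})\,l\,a_{(i+1)t}\,(a_{-t}\bar xa_t).
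\]
Now Lemma \ref{coef} and (\ref{gamma}) give
\[
\|A_T^n\|\leq CT^{C_2}\e^{(\lambda+\sigma)nt}+CM\leq CM .
\]

To pass from the scale in (a) to the scale in (c) takes $O(t)$ applications of (b). Thus $\e^{nt\,r(X,e)}\leq\nu(a_{nt},e)\leq CtM$ for all large $t$. Hence
\[
n\,r(X,e)\leq r_1+(n-1)r_2 .
\]
If $r(X,e)>r_1$ then letting $r_2$ decrease to $r(X,e)$ gives a contradiction. So $r(X,e)\leq r_1$, and $r_1>r(V)$ was arbitrary.
\end{proof}

\section{The main theorem}

\begin{theorem}\label{main}
Let $G$ be a real reductive group of inner type and let $V$ be a Harish-Chandra module. Every Hilbert globalization, $H'$, of $V$ has $r(H')\geq r(V)$. There is a Hilbert globalization, $(\pi,H)$, such that for every $r>r(V)$
\[
\|\pi(g)\|\leq C_r\e^{r|g|},\qquad g\in G .
\]
\end{theorem}

\begin{proof}
The first assertion is Theorem \ref{lower}. Let $H$ be as in Section \ref{norm}. We show, by descending induction on the dimension of the nilpotent orbit $\mathcal{O}$, that for each $r>r(V)$ we have $\nu(g,\xi)\leq C\e^{r|g|}$ on $G\times\mathcal{O}$. Let $(e,h,f)$ be a standard triple with $e\in\mathcal{O}$. The slice $e+\g^f$ is contracted to $e$ by $\Delta^{-1}$ and it meets $\mathcal{O}$ only at $e$. So each of its other points either is not nilpotent or lies in one of finitely many orbits of larger dimension. Thus the hypothesis of Theorem \ref{induct} holds, and Lemma \ref{reduce} completes the inductive step. The case $\mathcal{O}=\{0\}$ is the theorem, since $\nu(g,0)=\|\pi(g)\|$.
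\end{proof}

\begin{corollary}
$V$ has a Hilbert globalization of subexponential growth if and only if $\re\mu+\sigma(X,e)\leq0$ for all $X\in\p$, $\mu\in\mathbb{C}$ and $e\in\WF(V_{X,\mu})$.
\end{corollary}

\begin{corollary}
The least rate of growth for $V$ is the largest of the least rates for its composition factors. In particular, a module with unitarizable composition factors has a Hilbert globalization of subexponential growth.
\end{corollary}

\begin{proof}
A Hilbert globalization of $V$ yields one for each subquotient, with no larger growth. Conversely $V\mapsto V_{X,\mu}$ is right exact, so by Lemma \ref{wf} the number $r(V)$ is at most the largest of the corresponding numbers for the composition factors.
\end{proof}

In the next result analytic and continuous families are meant in the sense of \cite{W2}.

\begin{corollary}
An analytic family, $(V_x)$, of Harish-Chandra modules is globalized near each parameter by a continuous family of Hilbert representations whose rate of growth at every $x$ is $r(V_x)$.
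\end{corollary}

\begin{proof}
By \cite{W2}, Theorem 8.1, the family is globalized over a compact neighborhood by some continuous family of Hilbert representations, $\pi_x$. By van der Noort's theorem (\cite{W2}, Corollary E.7) one finite set of $K$--types meets all non-zero submodules of all the $V_x$ in that neighborhood. So the construction in Section \ref{norm} can be made with $A$ and $k_0$ independent of $x$. For $K$--finite $v,w$ the functions $p_{k,x}(\pi_x(g)v+w)$ are continuous in $(x,g)$, and by (\ref{cauchy}) they converge locally uniformly. Identify the completions with a fixed one by means of the positive square roots of the Gram operators on the isotypic components. Then the orbit map of a $K$--finite vector is weakly continuous in $(x,g)$ and has continuous norm. So it is continuous. The operators are locally uniformly bounded, so the same is true for all vectors.
\end{proof}

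We close with the principal series. Let $MAN$ be a minimal parabolic subgroup, $\tau\in\hat M$ and $\lambda\in\af_{\mathbb{C}}^*$. Let $I(\tau,\lambda)$ be the module obtained by normalized induction. For $X\in\af$ let $e_X$ be a generic element of the nilradical of a minimal parabolic subalgebra of $\lf$. It maximizes $\sigma(X,\cdot)$ among the nilpotent elements of $\lf$. Set $\varrho(X)=\frac12\sum_{j>0}j\dim\g_j$ and
\[
k(X)=\varrho(X)-\sigma(X,e_X)=\tfrac12\sum_{j>0}j\dim\ker(\ad e_X)_{|\g_j}.
\]

\begin{corollary}
$r(I(\tau,\lambda))$ is the supremum of $0$ and the numbers $\re\lambda(X)-k(X)$ with $X\in\af$, $|X|=1$. If $G$ is semisimple then $I(\tau,\lambda)$ has a Hilbert globalization of subexponential growth if and only if $\re\lambda(w\varpi)\leq k(\varpi)$ for every fundamental coweight, $\varpi$, and every $w$ in the Weyl group.
\end{corollary}

\begin{proof}
Changing $N$ does not change the composition factors. So, given $X$, we may assume that $\n_X\subset Lie(N)\subset\lf+\n_X$. Restriction of functions to $L$ then maps $I(\tau,\lambda)_{X,\mu}$, with $\mu=\lambda(X)-\varrho(X)$, onto a minimal principal series of $L$. Its wave front set contains $e_X$ (Lemma \ref{wf}). This gives one inequality.

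If $I(\tau,\lambda)_{X,\mu}\neq0$ then (\ref{contract}) shows that some coefficient of smooth vectors is asymptotic to $\e^{t\mu}$ along $a_t$. Such coefficients are dominated by the spherical function with parameter $\re\lambda$. So $\re\mu\leq\max_w\re\lambda(wX)-\varrho(X)$. This gives the other inequality.

Finally let $X=\sum x_i\varpi_i$, with $x_i>0$ and the sum over some of the fundamental coweights. Then $e_X$ commutes with these $\varpi_i$, and $k(X)=\sum x_i(\varrho(\varpi_i)-\sigma(\varpi_i,e_X))\geq\sum x_ik(\varpi_i)$. This implies the last assertion.
\end{proof}

For example, let $G=SL(n,\mathbb{F})$ with $\mathbb{F}=\mathbb{R},\mathbb{C}$ or $\mathbb{H}$, and let $q=\dim_{\mathbb{R}}\mathbb{F}$. Then $k(\varpi_i)=\frac q2\min(i,n-i)$. If $\lambda(X)=\sum\lambda_iX_{ii}$ with $\sum\lambda_i=0$ then the condition is $|\re\lambda_i|\leq q/2$ for all $i$. For $\mathbb{R}$ and $\mathbb{C}$ this is the bound familiar from the unitary dual \cite{Vo}. For $SL(3,\mathbb{R})$, $\lambda=\rho$ and the trace form, the least rate is $(1-\frac12)/|\varpi_1|=\sqrt{3/8}$.

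\section*{Appendices}
\appendix

\section{The operator calculus}

In the first lemma $(\pi,H)$ is any Hilbert representation. The constants depend on it only through a bound for $\|\pi(g)\|$, $|g|\leq1$.

\begin{lemma}\label{calc}
There is an integer, $m$, depending only on $G$ such that the following hold.

1. $\|\Op_T(b)\|\leq C|b|_m$ and $\|\Op_T(b)\Op_T(b')-\Op_T(bb')\|\leq CT^{-1}|b|_m|b'|_m$.

2. $\|\pi(g)\Op_T(b)\pi(g)^{-1}-\Op_T(gb)\|\leq C\e^{C|g|}T^{-1}|b|_m$.

3. If $u\in U(\g)$ has order $j$ and principal symbol $P$, and $b$ is supported in a fixed ball, then $\|T^{-j}\pi(u)\Op_T(b)-i^j\Op_T(Pb)\|\leq CT^{-1}|b|_m$.

4. If $\|\pi(\exp Y)\|\leq1+\Lambda|Y|^{1/2}$ for $|Y|\leq1$ then $\|\Op_T(b)^*-\Op_T(\bar b)\|\leq C\Lambda T^{-1/2}|b|_m$.
\end{lemma}

\begin{proof}
In the right regular representation, $R$, the operator $\Op_T(b)$ is a left invariant, properly supported semiclassical pseudodifferential operator of order $0$ with principal symbol $b$. So in that case 1., 3.\ and, for $|g|\leq1$, 2.\ are standard (\cite{NV}, Parts I and II; \cite{Z}, Chapters 9 and 14).

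Each of the operators to be estimated is $\pi(\phi)$ for a distribution, $\phi$, supported in a fixed compact set, $Q$. Let $U$ be a compact neighborhood of $1$ and let $\psi\in C_c^\infty(G)$ equal $1$ near $UQ$. If $v$ is smooth and $F(x)=\psi(x)\pi(x)v$ then $(R(\phi)F)(x)=\pi(x)\pi(\phi)v$ on $U$. Since $H$ is a Hilbert space, $R(\phi)$ has the same norm on $L^2(G;H)$ as on $L^2(G)$. So $\|\pi(\phi)\|\leq C\|R(\phi)\|$. The general case of 2.\ follows by iteration.

For 4.\ we may assume, by approximation, that $b$ has compact support. We have $|\check b(Y)|\leq C|b|_m|Y|^{-\dim G}(1+|Y|)^{-1}$ and $\|\pi(\exp Y)^*-\pi(\exp(-Y))\|\leq C\Lambda|Y|^{1/2}$ on $\supp\kappa$. Now integrate.
\end{proof}

Let $V$ be a Harish-Chandra module. A family $v_T\in\overline V$ is \emph{negligible} if every continuous seminorm of $v_T$ is $O(T^{-\infty})$. It is \emph{carried} by the compact set $\mathcal{C}\subset\g$ if every such seminorm is polynomially bounded and $v_T-\Op_T(b)v_T$ is negligible whenever $b\in C_c^\infty(\g)$ equals $1$ near $\mathcal{C}$.

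\begin{lemma}\label{carry}
Let $u_T$ be polynomially bounded in some Hilbert globalization of $V$ and let $v_T$ be carried by $\mathcal{C}$. Let $b\in C_c^\infty(\g)$ and $b'\in\mathbb{C}+C_c^\infty(\g)$.

1. $\Op_T(b)u_T$ is carried by $\supp b$, and $\Op_T(b')v_T$ by $\mathcal{C}\cap\supp b'$. If $b$ and $b'$ have disjoint supports then $\Op_T(b)\Op_T(b')u_T$ is negligible.

2. $\pi(g)v_T$ is carried by $g\mathcal{C}$, locally uniformly in $g$.

3. Let $\vf$ be a subalgebra. If $\beta\in C_c^\infty(\vf^*)$ equals the constant $\beta_0$ near the image of $\mathcal{C}$ in $\vf^*$ then $\Op_T^\vf(\beta)v_T-\beta_0v_T$ is negligible.

4. Suppose that, in a fixed chart on $G$, $\phi_T$ is a fixed test function times a function that is bounded by a power of $T$ and whose Fourier transform is supported in the ball of radius $RT$. Then $\pi(\phi_T)u_T$ is carried by the ball of radius $CR$, where $C$ depends only on the chart and the test function.
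\end{lemma}

\begin{proof}
Replace $v_T$ by $\Op_T(b)v_T$ with $b=1$ near $\mathcal{C}$ and supported close to $\mathcal{C}$. Each statement then concerns an operator $\pi(\phi)$, where $\phi$ is a convolution of the kernels involved and is supported in a fixed compact set. By non-stationary phase $\phi$ and all of its derivatives are $O(T^{-\infty})$. This is the calculus of semiclassical wave front sets on $G$ (\cite{Z}, 8.4; \cite{NV}), and it does not involve $\pi$. By the C-W theorem $(\phi,u)\mapsto\pi(\phi)u$ is continuous, with values in $\overline V$, for $u$ in any Hilbert globalization. The lemma follows.
\end{proof}

\section{Wave front sets}\label{appWF}

\begin{lemma}\label{wf}
1. $\WF(V)$ does not depend on the Hilbert globalization and is contained in $\mathcal{N}$.

2. $\WF(V)$ is the union of the wave front sets of the composition factors of $V$. If $F$ is finite dimensional then $\WF(V\otimes F)\subset\WF(V)$.

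3. The wave front set of a minimal principal series is $\mathcal{N}$.

4. $\xi\notin\WF(V)$ if and only if $\operatorname{tr}\Op_T(b)=O(T^{-\infty})$ for all $b$ supported near $\xi$. That is, $\WF(V)$ is the asymptotic support of the character in the sense of \cite{BV}.
\end{lemma}

\begin{proof}
If $b'=1$ near $\supp b$ then $\Op_T(b)$ and $\Op_T(b')^N\Op_T(b)$ differ by a negligible operator. With Lemma \ref{carry} 1.\ this gives the independence. If $\xi\notin\mathcal{N}$ then $V$ is annihilated by a central element of $U(\g)$ whose principal symbol does not vanish at $\xi$. So $\|\Op_T(b')\|=O(T^{-1})$ for $b'$ supported near $\xi$ (Lemma \ref{calc} 3.), and 1.\ follows.

The same factorization proves the first part of 2., since a product of triangular matrices with negligible diagonal is eventually negligible. For the second part expand the matrix of $\exp(Y/T)$ on $F$ in its Taylor series.

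On a minimal principal series $\Op_T(b)$ is a semiclassical pseudodifferential operator on $K/M$. Its principal symbol is $b$ composed with the moment map, whose image is $\mathcal{N}$. This proves 3.

For 4.\ let $h(b)$ be the Hilbert-Schmidt norm of $\Op_T(b)$. It is polynomially bounded. The trace norm of $\Op_T(b)$ is at most $Ch(b')^2\|\Op_T(b)\|+O(T^{-\infty})$. This gives one implication. If the traces are $O(T^{-\infty})$ near $\xi$ then so is $\operatorname{tr}\Op_T(b)^2$, by the asymptotic expansion of the product. For real $b$, Lemma \ref{calc} 4.\ then gives $h(b)^2\leq CT^{-1/2}h(b')^2+O(T^{-\infty})$. Iterating, $h(b)=O(T^{-\infty})$.
\end{proof}

By \cite{BV} the wave front set of an irreducible module lies in the associated variety of its annihilator and meets the dense orbit. So in the formula for $r(V)$ one may let $e$ run over the complex nilpotent orbits attached to the composition factors of $V_{X,\mu}$.

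\section{Matrix coefficients along a ray}

\begin{lemma}\label{coef}
Let $(\pi,H)$ be a Hilbert globalization of $V$, $X\in\p$ and $e\in\lf$. Let $\lambda\in\mathbb{R}$ be such that $e\notin\WF(V_{X,\mu})$ whenever $\re\mu\geq\lambda$. Then there are $b_0\in C_c^\infty(\g)$ equal to $1$ near $e$, a neighborhood, $U$, of $1$ in $G$ and a constant, $C_2$, such that with $F_0=\Op_T(b_0)$
\[
\|F_0\pi(u'a_su)F_0\|\leq CT^{C_2}\e^{\lambda s}+C_NT^{-N}\e^{Cs}
\]
for all $u,u'\in U$, $s\geq0$, $T\geq1$ and $N$.
\end{lemma}

\begin{proof}
The first part of the argument is the usual one (cf.\ \cite{W1}, 4.3 and 15.2). Let $v\in\overline V$, let $y$ be a smooth vector of the dual representation and set $\phi(s)=y(\pi(a_s)v)$. Choose $k$ so large that $\|\pi(a_s)\|$ times the norm of $\Ad(a_s)$ on $\n^{\otimes k}$ is $O(\e^{(\lambda-1)s})$. There is a non-zero polynomial, $Q$, with $Q(X)\in\n^kU(\g)+\operatorname{Ann}V$. For $k=1$ this holds because the center of $U(\lf)$ is finite over the center of $U(\g)$. In general one takes a product of translates of that polynomial. Hence
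\[
|Q(d/ds)\phi(s)|\leq C\e^{(\lambda-1)s}\|v\|_l\|y\|_l
\]
for suitable Sobolev norms. Decreasing $\lambda$ slightly, we may assume that no root of $Q$ has real part $\lambda$. Variation of constants gives
\[
\phi(s)=\sum_{\re\mu>\lambda}\sum_is^i\e^{\mu s}\beta_{\mu,i}(v,y)+O(\e^{\lambda s}\|v\|_l\|y\|_l),
\]
a finite sum with continuous bilinear forms $\beta_{\mu,i}$. By the uniqueness of such expansions $\beta_{\mu,i}(\cdot,y)$ vanishes on $\n^k\overline V$. It factors through the generalized $\mu$--eigenspace of $X$ on the quotient of $\overline V$ by the closure of $\n^k\overline V$.

That quotient is a smooth representation of $L$ of moderate growth in which the image of $V/\n^kV$ is dense. So the eigenspace is $\overline W$ for a Harish-Chandra module, $W$, whose composition factors occur in modules $\n^{\otimes j}\otimes V_{X,\mu'}$ with $\re\mu'\geq\re\mu$. By Lemma \ref{wf}, $e\notin\WF(W)$. Choose $\beta\in C_c^\infty(\lf)$, equal to $1$ near $e$, such that $\Op_T^\lf(\beta)$ is negligible on each of these finitely many $W$. If $\supp b_0$ and $U$ are small then Lemma \ref{carry} shows that $v=\pi(u)F_0v_0$ is fixed by $\Op_T^\lf(\beta)$ up to a negligible family, uniformly for $\|v_0\|\leq1$. Take $y=y_0\circ F_0\pi(u')$ with $\|y_0\|\leq1$. Then $\beta_{\mu,i}(v,y)=O(T^{-\infty})$ and $\|v\|_l\|y\|_l=O(T^{2l})$. This proves the lemma with $C_2=2l$.
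\end{proof}

\end{document}
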